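\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathrm{E}}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vt}{\vartheta}
\newcommand{\T}{\mathbb{T}}
\newcommand{\mm}{\mathbf{m}}

\title{Likelihood Theory for Block Models of Networks\\
with Bounded Degrees and Textual Edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Block models are fitted through their likelihood and compared through Laplace
approximations of its integral. The theory behind these procedures requires degrees
that grow with the network, so that the clusters can be recovered without error. This
paper establishes the classical likelihood theory for bounded expected degrees, where a
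positive proportion of the vertices is always misclassified. We consider any number of
groups, arbitrary positive connection intensities, and edges that may carry texts. We
prove that the model is locally asymptotically normal, that the maximum likelihood
estimator is asymptotically normal and efficient at rate $\sqrt M$, where $M$ is the
number of vertices, and that the Wilks, Bernstein--von Mises and Laplace approximations
hold. We require that the groups can be told apart better than by chance and that the
Fisher information does not jump as the edge density increases. The second condition
excludes only a vanishing proportion of densities. No decay of correlations, convexity,
or uniqueness of belief propagation fixed points is assumed. The results apply to the
stochastic topic block model, and to the two-group planted partition model above the
Kesten--Stigum threshold.
\end{abstract}

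\section{Introduction}

A block model fitted to a communication network returns group proportions, connection
probabilities and, when the edges carry texts, word distributions. One would like to know
how accurate these estimates are, whether the likelihood can be used to test hypotheses
about them, and how much each of them should cost in a model selection criterion. For
independent observations, the answers all follow from a quadratic expansion of the
log-likelihood. In a network where each individual has a bounded number of contacts, the
likelihood is a sum over exponentially many clusterings, none of which dominates. We prove
that the expansion nevertheless holds.

\subsection{Likelihood theory for block models}

For the stochastic block model (SBM), Celisse, Daudin and Pierre \cite{CDP} studied the
consistency of maximum likelihood and variational estimators in dense networks. Bickel,
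Choi, Chang and Zhang \cite{BCCZ} proved local asymptotic normality (LAN) and the
asymptotic normality of both estimators when the average degree grows faster than
$\log M$. Related results concern the posterior distribution of the groups \cite{MM} and
likelihood-based model selection \cite{WB}. These works rest on the fact that the
posterior concentrates on the true clustering, so that the observed likelihood is
equivalent to the complete data likelihood. This is false for bounded degrees, where a
positive proportion of the vertices is even isolated.

LAN with non-negligible missing information is known in other settings, for instance for
hidden Markov chains \cite{BRR}, where the influence of distant observations decays. No
such decay is available here. Whether distant labels matter depends on the parameters
\cite{GP}.

\subsection{Block models with bounded degrees}

Decelle, Krzakala, Moore and Zdeborov\'a \cite{DKMZ} proposed to maximize the likelihood
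by belief propagation and predicted several phase transitions, some of them
discontinuous. Rigorous work on the parameters has mostly relied on subgraph counts.
Bickel, Chen and Levina \cite{BCL} constructed moment estimators from trees. Mossel,
Neeman and Sly \cite{MNS15} showed that, for two symmetric groups, cycle counts give
consistent estimators above the Kesten--Stigum threshold and that no consistent estimator
exists below it. Learning the general sparse SBM is among the open problems listed in
\cite{Abbe}.

The likelihood itself has been studied at the scale of its logarithm divided by $M$
\cite{CKPZ,DM}, and in the phase where the groups cannot be detected \cite{MSS}. The
Fisher information of the symmetric model is considered in \cite{Gh}. To our knowledge,
the limiting distribution of the maximum likelihood estimator has not been obtained for
bounded degrees.

\subsection{Block models for texts and networks}

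Bouveyron, Latouche and Zreik \cite{BLZ} introduced the stochastic topic block model
(STBM), in which the topics of the documents sent along an edge depend on the groups of
its endpoints. They fit it by a classification variational EM algorithm and select its
dimensions with a criterion derived from Laplace approximations, following \cite{DPR}.
Texts of bounded length add a bounded amount of information to each edge. The difficulty
described above is therefore present in the STBM as well.

\subsection{Contributions and organization of the paper}

We prove LAN for block models with bounded expected degrees (Theorem~\ref{th:lan}) and
deduce the usual properties of likelihood and Bayesian inference (Theorem~\ref{th:mle}).
The main step is that the score of the observed network is asymptotically a linear
combination of counts of small trees labelled by the \emph{hidden} groups
(Proposition~\ref{pr:tree}). This holds however difficult the score is to compute. The
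proof uses that a tree has one more vertex than edges, together with a cancellation
between the effect of a vertex and that of its edges on the posterior. This cancellation
is a form of the stationarity of the Bethe free energy used in \cite{DKMZ}.

Several tools are borrowed: the decomposition of graph statistics of Janson and Nowicki
\cite{JN}, decorrelation by side information \cite{Mon,BC,CKPZ}, concentration of
posterior marginals by perturbation \cite{BP}, the notion of endogeny \cite{AB}, tree
moments \cite{BCL}, and the treatment of likelihood tails in \cite{IH}. The forms we need
are proved below.

Section~2 defines the model and Section~3 states the results. Section~4 applies them to
two models, and Section~5 discusses their limits. The proofs are in the appendix.

\section{The model}

\subsection{Context and notations}

We consider a directed network with $M$ vertices and $Q\ge2$ groups. Let $\mathcal W$ be a
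finite set of possible texts; a single element gives the SBM. The labels $Y_i$ are
independent with $\PP(Y_i=q)=\rho_q$. Given the labels, the variables
$X_{ij}\in\{0\}\cup\mathcal W$, $i\ne j$, are independent, with
\begin{equation}\label{eq:model}
 \PP(X_{ij}=w\mid Y)=\frac{t\,\lambda_{Y_iY_j}(w)}{M},\qquad w\in\mathcal W .
\end{equation}
The value $0$ means that there is no edge. Only $X=X^t$ is observed. The known factor
$t>0$ is called the \emph{density}. For $s<t$ we obtain $X^s$ from $X^t$ by keeping each
edge independently with probability $s/t$, and we always use this coupling.

The pair $(\rho,\lambda)$ depends on a parameter $\vt$ in a compact set
$\Theta\subset\mathbb R^p$. We assume that this map is smooth on a neighbourhood of
$\Theta$, has an injective differential, and takes values with positive entries. The true
value $\vt_0$ is interior to $\Theta$. We write $p_\vt(X)=\sum_y p_\vt(X,y)$ for the
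observed likelihood. All limits are taken as $M\to\infty$.

\subsection{Assumptions}

Let $\Gamma$ be the group of permutations of the labels that fix
$(\rho,\lambda)(\vt_0)$.
\begin{itemize}
\item[(H1)] No other point of $\Theta$ gives $(\rho,\lambda)(\vt_0)$ up to a permutation
of the labels, and $\Gamma$ fixes $(\rho,\lambda)(\vt)$ for all $\vt$ near $\vt_0$.
\item[(H2)] For some $t_0\ge0$ there are weights $g_j(w)\in[0,1]$, computed from
$X^{t_0}$, such that the numbers
\[
 d_q=\frac1M\sum_{j,w}\lambda_{qY_j}(w)\,g_j(w),\qquad q=1,\dots,Q,
\]
satisfy $1/\min_{q\ne r}|d_q-d_r|=O_P(1)$ under $\vt_0$.
\end{itemize}
Assumption (H1) deals with label switching. Assumption (H2) says that further edges would
tell any two groups apart better than by chance. The weights may depend on $\vt_0$ and
need not be efficiently computable.

Suppose that the vectors $(\sum_r\rho_r\lambda_{qr}(w))_{w}$, $q=1,\dots,Q$, are distinct,
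so that any two groups differ in how much they write or in what they write. Then $\Gamma$
is trivial and (H2) holds with $t_0=0$ and generic weights $g_j(w)=g(w)$. This is the case
for almost every $(\rho,\lambda)$.

\subsection{Score and information}

The normalized score and the Fisher information per vertex are
\[
 Z_M=M^{-1/2}\,\nabla\log p_\vt(X^t)\big|_{\vt=\vt_0},\qquad
 I_M=I_M(t)=\E[Z_MZ_M^\top].
\]
The matrix $I_M(t)$ is nondecreasing in $t$, since thinning does not depend on $\vt$. It
is bounded by the complete data information per vertex, which is $O(1+t)$. We say that
$t$ is \emph{regular} along a sequence of sizes $M$ if
\begin{equation}\label{eq:reg}
 \lim_{\delta\downarrow0}\ \limsup_{M}\ \mathrm{tr}\,[I_M(t+\delta)-I_M(t)]=0 .
\end{equation}

\section{Inference}

\subsection{Local asymptotic normality}

\begin{theorem}\label{th:lan}
(Proof in Appendix~\ref{a:lan}) Assume (H1) and (H2), and let $t>t_0$ be regular along a
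sequence of sizes. Along this sequence and under $\vt_0$, the eigenvalues of $I_M$ are
eventually bounded away from $0$ and $\infty$, the vector $I_M^{-1/2}Z_M$ converges in
law to $\mathcal N(0,\mathrm{Id})$, and for every $A>0$,
\[
 \sup_{|h|\le A}\left|\log\frac{p_{\vt_0+h/\sqrt M}(X)}{p_{\vt_0}(X)}
 -h^\top Z_M+\frac12h^\top I_Mh\right|=o_P(1).
\]
\end{theorem}

\subsection{Estimation, testing and integrated likelihood}

Let $\hat\vt$ maximize $p_\vt(X)$ over $\Theta$. Let $\varpi$ be a bounded prior density
on $\Theta$ that is continuous and positive at $\vt_0$.

\begin{theorem}\label{th:mle}
(Proof in Appendix~\ref{a:mle}) Under the conditions of Theorem~\ref{th:lan}:
\begin{itemize}
\item[(a)] $\sqrt M(\hat\vt-\vt_0)=I_M^{-1}Z_M+o_P(1)$, so that
$\sqrt M\,I_M^{1/2}(\hat\vt-\vt_0)$ converges in law to $\mathcal N(0,\mathrm{Id})$.
\item[(b)] $2\log\big(p_{\hat\vt}(X)/p_{\vt_0}(X)\big)$ converges in law to $\chi^2_p$.
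\item[(c)] The total variation distance between the posterior distribution of $\vt$ and
$\mathcal N(\hat\vt,(MI_M)^{-1})$ is $o_P(1)$.
\item[(d)] The integrated likelihood satisfies
\[
 \log\int_\Theta p_\vt(X)\varpi(\vt)\,d\vt=\log p_{\hat\vt}(X)-\frac p2\log\frac M{2\pi}
 -\frac12\log\det I_M+\log\varpi(\vt_0)+o_P(1).
\]
\end{itemize}
\end{theorem}

In a LAN model, the expansion (a) characterizes efficient estimators
\cite[Chapter~8]{vdV}. By (c), the matrix $I_M$ can be estimated from the shape of the
posterior. The confidence region given by (b) does not require it.

\subsection{Range of validity}

Each approximation in the two theorems can be written as $\varepsilon_M(t)\to0$ for an
error $\varepsilon_M(t)\in[0,1]$. One may take the bounded Lipschitz distance for a
convergence in law, and $\E[1\wedge|\cdot|]$ for an $o_P(1)$ term.

\begin{proposition}\label{pr:reg}
Every sequence of sizes has a subsequence along which all but countably many densities
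are regular. Consequently, under (H1) and (H2),
\[
 \int_{t_0}^{t_1}\varepsilon_M(t)\,dt\longrightarrow0\qquad\text{for every }t_1>t_0,
\]
along the full sequence and without any regularity assumption.
\end{proposition}

\begin{proof}
By Helly's theorem, the monotone functions $\mathrm{tr}\,I_M$ converge pointwise along a
subsequence. Every continuity point of the limit is regular. The second claim follows
from the two theorems by dominated convergence along such subsequences.
\end{proof}

The exceptional densities can also be avoided by design. Draw $U$ uniformly in
$(1-\epsilon,1)$, keep each edge with probability $U$, and use the likelihood at density
$Ut$. By Proposition~\ref{pr:reg}, the approximations then hold at \emph{every} $\vt_0$
satisfying (H1) and (H2), and every $t$ with $(1-\epsilon)t>t_0$.

\subsection{Decomposition of the score}\label{s:dec}

For a vertex $i$, let $\E_i$ be the conditional expectation given all labels and edge
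variables that do not involve $i$. For an ordered pair $e$, let $\E_e$ be the conditional
expectation given all labels and all edge variables except $X_e$. These orthogonal
projections commute, and $\E_e\E_i=\E_i$ when $i\in e$. As in \cite{JN}, every function
of $(X,Y)$ therefore has an orthogonal decomposition $F=\sum_HF_H$. It is indexed by the
directed graphs $H$ whose vertex set is a subset of $\{1,\dots,M\}$. The component $F_H$
is annihilated by $\E_i$ and $\E_e$ for the vertices and edges of $H$, and is fixed by all
the others.

Let $\Pi_kF$ be the sum of the components indexed by trees with between $1$ and $k$
vertices, two opposite edges counting as a cycle. A tree has one more vertex than edges,
so $T=\Pi_kF$ satisfies
\begin{equation}\label{eq:euler}
 T=\sum_i(1-\E_i)T-\sum_e(1-\E_e)T .
\end{equation}
We write $\|\cdot\|$ for the $L^2$ norm of a random variable.

\begin{proposition}\label{pr:tree}
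(Proof in Appendices~\ref{a:hints}--\ref{a:remove}) Assume (H1) and (H2), and fix $t>t_0$
and $h\in\mathbb R^p$. Let the data be drawn under $\vt_M=\vt_0+O(M^{-1/2})$, and put
$z^t=M^{-1/2}h^\top\nabla\log p_{\vt_M}(X^t)$. If
\begin{equation}\label{eq:nojump}
 \lim_{\delta\downarrow0}\limsup_M\big(\|z^{t+\delta}\|^2-\|z^t\|^2\big)=0,
\end{equation}
then $\lim_{k\to\infty}\limsup_M\|z^t-\Pi_kz^t\|=0$.
\end{proposition}

The proof first gives the statistician noisy labels, called hints, for some vertices.
This makes the posterior regular enough to compare the two sums in \eqref{eq:euler}. We
then show that the hints could have been simulated from a few additional edges, which by
\eqref{eq:nojump} carry little information.

\section{Application to two models}

\subsection{The stochastic topic block model}

Consider the STBM of \cite{BLZ} with connection probabilities $c_{qr}/M$, a vocabulary of
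$V$ words and $K\le\min(Q^2,V)$ topics. Suppose that the number $N\ge1$ of words on an
edge has a known law $\nu$ with finite support. Given the topic proportions $\theta$ and
the word distributions $\beta$, this is model \eqref{eq:model} with $t=1$ and
\[
 \lambda_{qr}(w_1,\dots,w_N)=c_{qr}\,\nu(N)\prod_{n=1}^N\sum_{k=1}^K\theta_{qrk}\beta_{kw_n}.
\]
The data depend on $\theta$ and $\beta$ only through the $Q^2\times V$ stochastic matrix
$\theta\beta$. Near positive factors of rank $K$, these matrices form a manifold of
dimension $K(Q^2+V-K)-Q^2$. We take $\vt=(\rho,c,\theta\beta)$ in a chart, so that
\[
 p=Q-1+K(Q^2+V-K).
\]
Let $\Theta$ be a compact set with negligible boundary, no two points of which are
relabellings of each other.

The expected out-degrees $\sum_r\rho_rc_{qr}$ are distinct for almost every $\vt_0$, so
(H1) and (H2) hold with $t_0=0$. Changing the density amounts to rescaling $c$.
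Proposition~\ref{pr:reg} and Fubini's theorem along rays then show that \emph{the
approximations of Theorems~\ref{th:lan} and~\ref{th:mle} hold outside a subset of $\Theta$
whose Lebesgue measure tends to zero}. In particular, they hold with no further condition
when $\vt_0$ is drawn from a continuous prior density.

The criterion of \cite{BLZ} approximates an integrated \emph{complete data} likelihood.
Theorem~\ref{th:mle}(d) gives the expansion for the observed data. Every identifiable
parameter costs $\frac12\log M$, including the parameters of the texts.

\subsection{The planted partition model}

Take two groups of equal probability, no text, $\lambda_{11}=\lambda_{22}=a$ and
$\lambda_{12}=\lambda_{21}=b$, with $\vt=(a,b)$ and $a\ne b$. The groups have the same
expected degree, and (H1) holds with $\Gamma$ the group of order two.

If we forget orientations, the Kesten--Stigum condition reads $t(a-b)^2>a+b$. When it
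holds at $t_0$, one can find a set of vertices whose intersections with the two groups
differ in size by a positive multiple of $M$ \cite{Mas,MNS18}. The indicator of this set
satisfies (H2). Hence \emph{the maximum likelihood estimator of $(a,b)$ is efficient and
asymptotically normal at rate $\sqrt M$, for all but a vanishing proportion of the
densities above the threshold}. Below the threshold no consistent estimator exists
\cite{MNS15}, so an assumption such as (H2) cannot be dispensed with.

\section{Conclusion}

We have shown that likelihood inference in block models has its classical properties when
degrees are bounded, although the clustering cannot be recovered. The results are
normalized by the finite-size information $I_M$. We have not proved that $I_M$ converges,
and we have not located the exceptional densities. We expect them to be the discontinuous
transitions predicted in \cite{DKMZ}. The theorems concern the exact likelihood, and they
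do not provide an algorithm to maximize it. Classification and variational surrogates,
and models with more groups than needed, require a separate analysis.

\appendix
\section{Appendix}

Constants $C$ do not depend on $M$, and $o$ denotes a fixed vertex. Let $S$ be the
derivative of the complete data log-likelihood in the direction $h$. It has the form
\[
 S=\sum_ia(Y_i)+\sum_es_e,\qquad \E\,a(Y_i)=0,\quad \E[s_e\mid Y]=0 .
\]
Here $s_e$ is a bounded function $b_e$ of the text and the two labels when $X_e\neq0$, and
$s_e=O(1/M)$ otherwise. Thus $S=\Pi_2S$, and the observed score is $\E[S\mid X]$.

Given the labels, inserting an edge $e$ with text $w$ multiplies the probability of a
configuration by $t\lambda_e(w)M^{-1}(1+O(1/M))$. We call this the \emph{insertion
formula}. It turns a sum over the edges present at $o$ into an average over a fixed second
endpoint. It also shows that an $o_P(1)$ statement about finitely many fixed vertices
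remains true for the vertices of a ball around $o$, after some edges of that ball have
been deleted.

\subsection{Tree statistics}\label{a:trees}

Write $\xi_i=Y_i$. When hints are present, $\xi_i$ will be the pair formed by $Y_i$ and
the hint of $i$, and the decomposition of Section~\ref{s:dec} is unchanged.

A \emph{tree sum} is a sum $\sum_HT_H$ over trees of bounded size, where $T_H$ depends
only on the variables carried by $H$ and
$|T_H|\le C\prod_{e\in H}(\one[X_e\ne0]+1/M)$.

\begin{lemma}\label{l:cum}
Joint cumulants of order at least two of tree sums are $O(M)$, uniformly in $\vt$.
\end{lemma}

\begin{proof}
The cumulant of $T_{H_1},\dots,T_{H_j}$ vanishes unless the union of the $H_l$ is
connected. If this union has $v$ vertices, it has at least $v-1$ edges, and the cumulant
is $O(M^{1-v})$. There are $O(M^v)$ such unions.
\end{proof}

Centred tree sums divided by $\sqrt M$ therefore have bounded moments and jointly Gaussian
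limit points. In particular, $S/\sqrt M$ has bounded moments, and so has the normalized
observed score.

Neighbourhoods of $o$ converge to a multitype Poisson Galton--Watson tree $\T$, which
carries the $\xi$'s, the orientations and the texts. A function of a ball of fixed radius
is called \emph{local}. We view it both as a function on $\T$ and as a function of the
network around $o$.

\begin{lemma}\label{l:proj}
If $F$ is invariant under vertex permutations and $\|F\|^2\le CM$, then $\Pi_kF$ is a tree
sum.

Let $\gamma$ be invariant under the permutations fixing $o$, with $\|\gamma\|\le C$. Let
$\phi_k$ be the sum of its components on the trees that contain $o$ and have at most $k$
vertices. Along a subsequence there are $\bar\gamma\in L^2(\T)$ and local functions
$\bar\phi_k$ such that
\begin{itemize}
\item $\E[\gamma f]\to\E[\bar\gamma f]$ for every bounded local $f$;
\item $\phi_k-\bar\phi_k\to0$ in every $L^m$, and $\bar\phi_k$ has moments of all orders;
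\item $\bar\phi_k\to\bar\gamma-\E\bar\gamma$ in $L^2(\T)$ as $k\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
The components on a tree with $v\ge2$ vertices are spanned by the products
\[
 \prod_i\one[\xi_i=x_i]\ \prod_e\big(\one[X_e=w_e]-t\lambda_e(w_e)/M\big).
\]
These products are asymptotically orthogonal and their squared norms are of order
$M^{1-v}$. For $v=1$ we use a basis of centred functions of $\xi_i$. There are of the
order of $M^v$ copies of the tree, so the coefficients of $\Pi_kF$ are bounded.

For a decorated rooted tree $\tau$, let $\chi_\tau$ be the sum of these products over the
embeddings that send the root to $o$. Expand the product over the edges. Every factor
$-t\lambda_e/M$ detaches a subtree, whose number of copies divided by $M$ converges to a
constant in every $L^m$. Hence $\chi_\tau$ is asymptotically the number of rooted copies
of $\tau$ plus a linear combination of counts of smaller rooted trees and a constant. The
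Gram matrix of the $\chi_\tau$ with at most $k$ vertices has an invertible limit.

Define $\bar\gamma$ by weak compactness. Then $\phi_k$ converges to the projection
$\bar\phi_k$ of $\bar\gamma$ on the span of the centred counts of rooted trees with at
most $k$ vertices. Finally, these counts and the constants span a dense subspace of
$L^2(\T)$. Indeed, the indicator of a given ball is, up to a constant factor, the number
of its copies whose interior vertices have no further edge. We expand this last condition
as $\one[N=0]=\sum_j(-1)^j\binom Nj$, and the series converges in $L^2$ because degrees
have Poisson tails.
\end{proof}

\subsection{Moments of additional edges}\label{a:mom}

For $d\in\mathbb R^Q$, let $\mm(\rho,\lambda,d)$ be the vector with coordinates
\[
 \sum_q\rho_qd_q^k\quad(0\le k<2Q),\qquad
 \sum_{q,r}\rho_q\rho_r\lambda_{qr}(w)\,d_q^kd_r^l\quad(0\le k,l<Q,\ w\in\mathcal W).
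\]
Suppose that the $d_q$ are distinct. The first coordinates determine the measure
$\sum_q\rho_q\delta_{d_q}$ among measures with at most $Q$ atoms, and their Jacobian is a
confluent Vandermonde matrix up to nonzero column factors. The remaining coordinates then
determine $\lambda$ by Vandermonde inversion. Let $\mathcal K$ be a compact set of vectors
with distinct coordinates. By compactness, for $d\in\mathcal K$, for $d'$ bounded and for
parameters in a compact neighbourhood of $\Theta$,
\begin{equation}\label{eq:inv}
 \min_\tau\big|(\rho',\lambda',d')-\tau(\rho,\lambda,d)\big|
 \le C\,\big|\mm(\rho',\lambda',d')-\mm(\rho,\lambda,d)\big| ,
\end{equation}
where $\tau$ runs over the permutations of the labels.

Let $s\ge t_0$ and $\delta>0$. Consider the edges of $X^{s+\delta}$ that are not in $X^s$.
Among them, count the out-stars with $k$ edges. Count also the edges with text $w$ that
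come with $k$ further out-edges at their origin and $l$ out-edges at their end. Give the
weight $g_j(w')$ to each edge of these out-stars that points to $j$ with text $w'$. Take
the edges of each star in order, and divide by $M\delta^k$ and $M\delta^{k+l+1}$
respectively. This defines a statistic $\hat\mm$.

Given $(X^s,Y)$, the new edges are independent, so the bound of Lemma~\ref{l:cum} applies
conditionally. The conditional mean of $\hat\mm$ is $\mm$ evaluated at the empirical group
proportions and at the vector $d$ of (H2). The error in this mean is $O(1/M)$ times one
plus the average degree. Therefore, uniformly in the parameter,
\begin{equation}\label{eq:mom}
 \sqrt M\big(\hat\mm-\mm(\rho,\lambda,d)\big)\ \text{ has bounded moments of every order.}
\end{equation}

\begin{lemma}\label{l:test}
Let $t>t_0$ and $\epsilon>0$. There are events $\mathcal A$, determined by
$(X^{t_0},X^t)$, such that $\liminf\PP_{\vt_0}(\mathcal A)\ge1-\epsilon$ and, for every $n$
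and all $\vt$ in a neighbourhood of $\Theta$,
\[
 \PP_\vt(\mathcal A)\le C_n\big(1+\sqrt M\,|\vt-\vt_0|\big)^{-n}.
\]
\end{lemma}

\begin{proof}
Take $s=t_0$ and $\delta=t-t_0$. Let $\mathcal A$ be the event that $\hat\mm$ is within
$A/\sqrt M$ of $\{\mm(\rho(\vt_0),\lambda(\vt_0),d):d\in\mathcal K\}$. The first claim
follows from (H2) and \eqref{eq:mom} when $A$ and $\mathcal K$ are large. By
\eqref{eq:inv}, (H1) and the injectivity of the differential,
$\mm(\rho(\vt),\lambda(\vt),d')$ is at distance at least $|\vt-\vt_0|/C$ from this set,
whatever the bounded vector $d'$. The second claim follows from \eqref{eq:mom} and
Markov's inequality.
\end{proof}

\subsection{The posterior with hints}\label{a:hints}

From here to the end of Appendix~\ref{a:remove}, the data are drawn under $\vt_M$. Fix
$0<\alpha<1$ and the invertible stochastic matrix
$R=(1-\alpha)\one\one^\top/Q+\alpha\,\mathrm{Id}$. Independently for each vertex, draw
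$B_i$ from row $Y_i$ of $R$ and draw $U_i$ uniformly in $[0,1]$. The \emph{hint} $B_i$ is
revealed when $U_i\le\eta$.

Let $G$ denote the network together with its hints, and let $G_{-I}$ be the same
observation with the hints on a set $I$ erased. Brackets $\langle\cdot\rangle$ and $\Cov$
refer to the posterior distribution of $Y$ given $G$, unless another configuration is
indicated. In covariances, labels are viewed as indicator vectors. We put
\[
 \hat S=\langle S\rangle,\quad m_v(q)=\langle\one[Y_v=q]\rangle,\quad
 \zeta_v(q)=\langle S\mid Y_v=q\rangle-\hat S,\quad \psi_v(q)=m_v(q)\zeta_v(q).
\]
Thus $\psi_v=\Cov(S,Y_v)$. Since $m_v(q)\ge C^{-1-\deg v}$, we have $1/m_v(q)=O_P(1)$.
Finally, let $\omega_M(\eta)=\E|m_o(G_{-o})|^2$, which is nondecreasing in $\eta$.

\begin{lemma}\label{l:hints}
For every sequence of sizes there are $\eta\in(0,1/2)$ and a subsequence along which the
following hold.
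\begin{itemize}
\item[(P1)] $\E\max_y\Cov(S,\one[Y_I=y])^2\le C^{|I|}$ for every set $I$.
\item[(P2)] $\E\sum_x(1+\deg x)\,|\Cov_{G_{-o}}(Y_o,Y_x)|^2\le C$.
\item[(P3)] For every fixed $I$ and $y$,
\[
 \langle\one[Y_I=y]\rangle=\prod_{v\in I}m_v(y_v)+o_P(1),\qquad
 \langle S\mid Y_I=y\rangle=\hat S+\sum_{v\in I}\zeta_v(y_v)+o_P(1).
\]
\item[(P4)] $\lim_{\epsilon\downarrow0}\limsup_M[\omega_M(\eta+\epsilon)-\omega_M(\eta)]=0$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Choice of $\eta$.} For $|I|=L$, put
\[
 J_L(\eta)=\big\|\E[S\mid G_{-I},B_I]-\E[S\mid G_{-I}]\big\|^2 ,
\]
which is nondecreasing in $L$. Let $v_n$ be the second moment of the posterior mean of $S$
given the network and $n$ hints. Then $J_L=\E[v_{N+L}-v_N]$, where $N$ is binomial with
parameters $M-L$ and $\eta$. When $\eta$ is uniform, $N$ is uniform on $\{0,\dots,M-L\}$.
Since $v_M\le CM$, this gives $\int_0^1J_L\,d\eta\le CL$.

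Next, let $F=\sqrt{1+\deg x}\,\one[Y_x=q]$. Differentiating in $\eta$ and using the
invertibility of $R$, we get
\[
 \frac d{d\eta}\|\langle F\rangle\|^2
 =\sum_v\big\|\E[F\mid G_{-v},B_v]-\E[F\mid G_{-v}]\big\|^2
 \ge C^{-1}\sum_v\E|\Cov_{G_{-v}}(F,Y_v)|^2 .
\]
By exchangeability, the left side of (P2) thus has a bounded integral in $\eta$. So has
$\sum_j8^{-j}J_{4^j\wedge M}$.

Pass to a subsequence along which $\omega_M$ converges pointwise. By Fatou's lemma, there
is a continuity point $\eta\in(0,1/2)$ of the limit at which both quantities are bounded
along a further subsequence. This gives (P2), (P4) and $J_L\le CL^{3/2}$ for all $L$.

\emph{Proof of (P1).} Let $c(x)=\Cov_{G_{-I}}(S,\one[B_I=x])$. We have
$\E\sum_xc(x)^2\le J_L$. Inverting $R^{\otimes I}$ gives (P1) for $G_{-I}$. Restoring the
hints reweights the posterior by a function of $Y_I$ whose extreme values have ratio at
most $C^L$. This proves (P1).

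\emph{Proof of (P3).} By (P2), two fixed labels are asymptotically independent under the
posterior. This is preserved by restoring a hint. The posterior covariance matrix $\Sigma$
of all the labels therefore has Frobenius norm $o_P(M)$. For any event $D$,
\[
 \sum_v|\Cov(\one_D,Y_v)|^2\le\|\Sigma\|_{\rm op}=o_P(M).
\]
Take $D=\{Y_I=y\}$ and use exchangeability. Induction on $|I|$ gives the first part of
(P3).

For the second part, let $P$ be the product of the marginal laws of the $B_v$, $v\in I$,
given $G_{-I}$. These marginals are bounded below. Hence, with probability tending to one,
the conditional law of $B_I$ is at most $2P$. On this event,
\[
 \sum_x\frac{c(x)^2}{P(x)}\le2\,\mathrm{Var}\big(\E[S\mid G_{-I},B_I]\,\big|\,G_{-I}\big),
\]
and the right side has expectation $2J_L$. Decompose $c/P=\sum_{I'\subset I}c_{I'}$
orthogonally in $L^2(P)$. The component $c_{I'}$ depends only on the marginals of $c$ and
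$P$ on $I'$. By exchangeability, its squared norm has expectation at most
$CL^{3/2}/\binom L{|I'|}$ on that event.

For fixed $I'$ and $L$, the law of this norm is asymptotically the same whether it is
computed from $G_{-I}$ or from $G_{-I'}$. Indeed, it depends on the set of hinted vertices
only through its size, and the two binomial laws of this size are at total variation
distance $o(1)$. Letting $L\to\infty$ shows that $c_{I'}=o_P(1)$ when $|I'|\ge2$.

So, for fixed $I$, the function $c/P$ is a sum of functions of one vertex, up to $o_P(1)$.
Inverting $R^{\otimes I}$ and using the first part of (P3), we find that the same is true
of $y\mapsto\E[S\mid G_{-I},Y_I=y]$. This function equals $\langle S\mid Y_I=y\rangle$.
Averaging over all coordinates but one identifies its terms.
\end{proof}

We keep this value of $\eta$ and this subsequence in the next two sections. We also need
the effect of the absent edges at a vertex. Let $n_r$ be the proportion of label $r$, and
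put $\bar\lambda_{qr}=\sum_w(\lambda_{qr}(w)+\lambda_{rq}(w))$. Given $Y_o=q$ and the
other labels, the vertex $o$ is isolated with probability
\begin{equation}\label{eq:iso}
 e^{-t(\bar\lambda\rho)_q}\Big[1-t\sum_r\bar\lambda_{qr}(n_r-\rho_r)
 +O\big(|n-\rho|^2+1/M\big)\Big].
\end{equation}
In particular, the posterior marginal of an isolated vertex converges to a deterministic
function of its hint.

\subsection{Locality of the posterior}\label{a:local}

The next lemma says that posterior means can be computed locally by someone who knows the
true labels.

\begin{lemma}\label{l:local}
Along a further subsequence, there is an orthogonal projection $\mathcal P$ on $L^2(\T)$
such that
\[
 \|\langle f\rangle-f'\|\longrightarrow\|\mathcal Pf-f'\|_{L^2(\T)}
\]
for all bounded local functions $f$ and $f'$.
\end{lemma}

\begin{proof}
\emph{Step 1: the empirical law $\hat\mu$ of the $m_v$ over unhinted vertices
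concentrates.} Let $\Phi$ be the logarithm of the posterior normalizing constant, written
with the factor $\lambda$ for each edge present. Resampling the variables that involve a
vertex changes $\Phi$ by at most $C$ times one plus its old and new degrees. Hence
$\mathrm{Var}\,\Phi\le\sum_i\|(1-\E_i)\Phi\|^2=O(M)$.

Fix $u\in(0,1)^Q$ and put $x=Ru$. For each $v$ with $\eta<U_v\le\eta+\epsilon$, reveal a
bit equal to $1$ with probability $u(B_v)$. The resulting $\Phi'$ also has variance
$O(M)$. Reveal the bits one at a time. The increment at $v$ is bounded, and its
conditional mean is $\varphi(x^\top m_v')$, where
$\varphi(s)=s\log s+(1-s)\log(1-s)$ and $m'_v$ is the current marginal of $Y_v$.

Apart from independent randomness, the current observation contains $G$ and is contained in
the observation at level $\eta+\epsilon$ without the hint of $v$. So
$\E|m'_v-m_v|^2\le\omega_M(\eta+\epsilon)-\omega_M(\eta)$. The vertices concerned form a
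uniform sample of the unhinted ones. By (P4),
\[
 \lim_{\epsilon\downarrow0}\limsup_M\
 \E\left|\frac{\Phi'-\Phi}{\epsilon M}-\int\varphi(x^\top m)\,d\hat\mu(m)\right|=0 .
\]
The integral therefore concentrates, for every $x$ in a neighbourhood of $\one/3$. Its
derivatives in $x$ at $\one/3$ are nonzero multiples of the moments of $\hat\mu$, so these
integrals determine $\hat\mu$. Along a subsequence, $\hat\mu$ thus converges in
probability to a deterministic law $\mu$. By (P3), the empirical law of the pairs
$(Y_v,m_v)$ over unhinted vertices converges to $m(q)\mu(dm)$.

\emph{Step 2: the posterior in a ball.} Condition on the ball of radius $\ell+1$ around
$o$, with its labels and hints. Delete the edges that have an endpoint within distance
$\ell$ of $o$, and erase the hints of the leaves. What remains has the law of the model
conditioned on the labels of the ball, on its interior vertices being isolated with the
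given hints, and on its leaves being unhinted.

In this configuration, the posterior on the ball is asymptotically a product, by (P3). The
interior marginals are deterministic in the limit, by \eqref{eq:iso}. By Step~1 and
exchangeability, the marginals $m_v$ of the leaves are asymptotically independent, with
laws $m(Y_v)\mu(dm)$ up to normalization.

Restoring the edges and hints multiplies the posterior by their likelihood. For a bounded
$f$ of radius at most $\ell$, it follows that
\begin{equation}\label{eq:ball}
 \langle f\rangle=\Phi_f\big(\text{ball},(m_v)_{v\ \rm leaf}\big)+o_P(1).
\end{equation}
Here $\Phi_f$ is the mean of $f$ under the corresponding Gibbs measure on the finite tree.
It is continuous in the $m_v$.

\emph{Step 3: the leaves have little influence.} Suppose that $o$ is unhinted and take
$f=\one[Y_o=q]$. Resampling $m_v$ reweights the Gibbs measure on the interior vertices by
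a function of $Y_x$, where $x$ is the parent of $v$. Since $\lambda$ is positive, the
extreme values of this function have ratio at most $C$. So $\Phi_f$ changes by at most
$C|\Cov(Y_o,Y_x)|$, the covariance being taken in that Gibbs measure.

By the Efron--Stein inequality, \eqref{eq:ball} and Fatou's lemma, the limiting law
satisfies
\[
 \E\,\mathrm{Var}(\Phi_f\mid\text{ball})\le
 C\liminf_M\ \E\sum_{x:\,\mathrm{dist}(o,x)=\ell}\deg(x)\,|\Cov_{G_{-o}}(Y_o,Y_x)|^2 .
\]
By (P2), the right side is summable in $\ell$, and so it tends to zero. The marginal of an
unhinted vertex can therefore be approximated arbitrarily well in $L^2$, as $M\to\infty$,
by fixed local functions.

By the insertion formula, the same is true of the marginals of the leaves in
\eqref{eq:ball}, and hence of $\langle f\rangle$ for every bounded local $f$. The
approximants form a Cauchy sequence in $L^2(\T)$, and we call its limit $\mathcal Pf$. The
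map $\mathcal P$ is linear, contractive, self-adjoint and idempotent because
$\langle\cdot\rangle$ is.
\end{proof}

\subsection{The score with hints}\label{a:cancel}

Let $G^\circ$ be $G$ with the edges and the hint of $o$ removed. For a present edge $e$,
let $D_eF=F(G)-F(G-e)$, the labels being unchanged. We use the following notation.
\begin{itemize}
\item $\gamma=\hat S(G)-\hat S(G^\circ)$.
\item $\bar\psi=M^{-1}\sum_v\psi_v$ and $\kappa=t\bar\lambda\bar\psi\in\mathbb R^Q$.
\item For an edge $e$ between $o$ and $u$, the matrix $\lambda_e$ gives the intensity of
its text and orientation as a function of $(Y_o,Y_u)$, and
\[
 \Psi_{u\to o}=\frac{m_o^\top\lambda_e\psi_u}{m_o^\top\lambda_em_u}
 \quad\text{evaluated in }G-e .
\]
\end{itemize}

\begin{lemma}\label{l:cavity}
There is a random variable $c$ that does not depend on the variables involving $o$ such
that, for the edges $e$ at $o$,
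\begin{align}
 D_e\hat S&=\langle b_e\rangle+\Psi_{u\to o}+\Psi_{o\to u}+o_P(1),\label{eq:edge}\\
 \gamma&=\langle S-\E_oS\rangle+\sum_{e\ni o}\Psi_{u\to o}-m_o^\top\kappa+c+o_P(1).
 \label{eq:vertex}
\end{align}
All terms of \eqref{eq:vertex} are bounded in $L^2$. The square of each term of
\eqref{eq:edge}, summed over $e\ni o$, has bounded expectation.
\end{lemma}

\begin{proof}
Let $I$ consist of $o$ and its neighbours. The posterior in $G$ is the posterior in
$G^\circ$ reweighted by a function $\Lambda$ of $Y_I$, whose extreme values have ratio at
most $C^{1+\deg o}$. Hence
\[
 \gamma=\langle S(G)-S(G^\circ)\rangle
 +\Cov_{G^\circ}(S,\Lambda)/\langle\Lambda\rangle_{G^\circ}.
\]
By the insertion formula and (P1), $\E\gamma^2\le\sum_jC^{j+1}/j!<\infty$. The same
argument bounds $D_e\hat S$. We also have $|\Psi_{u\to o}|\le C|\psi_u(G-e)|$ and
\[
 \E\Big(\sum_{e\ni o}|\Psi_{u\to o}|\Big)^2
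 \le C\,\E\big[(1+\deg o)|\psi_u|^2\big]\le C
\]
for a fixed $u\ne o$. The last bound follows by averaging over $o$, since the average
degree is bounded outside an event of exponentially small probability. Finally,
$\bar\psi=\Cov(S,n)$ has bounded moments.

Apply (P3) in $G-e$ to the two endpoints of $e$. It gives
\[
 D_e\hat S=\langle b_e\rangle+\langle\zeta_u(Y_u)+\zeta_o(Y_o)\rangle+o_P(1),
\]
where the $\zeta$'s are computed in $G-e$. This is \eqref{eq:edge}. In the same way, (P3)
in $G^\circ$ gives
\[
 \gamma=\sum_{e\ni o}\langle b_e\rangle+\sum_{v\in I}\langle\zeta^\circ_v(Y_v)\rangle+o_P(1),
\]
where $\zeta^\circ$ is computed in $G^\circ$.

By (P3), inserting edges or hints away from a vertex $u$ changes $m_u$ and $\zeta_u$ by
$o_P(1)$. For a neighbour $u$, the term $\langle\zeta_u^\circ(Y_u)\rangle$ is therefore
$\Psi_{u\to o}+o_P(1)$. For the same reason and by (P1), $\bar\psi(G)$ and
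$\bar\psi(G^\circ)$ differ by $o_P(1)$.

It remains to compute $\zeta_o^\circ$. The variable $S'=\E_oS$ is the sum of the terms of
$S$ that do not involve $o$. By the law of large numbers, there is a bounded deterministic
function $\bar a$ such that
\[
 S(G^\circ)-S'=\bar a(Y_o)+o_P(1),\qquad
 S-\E_oS=\sum_{e\ni o}b_e+\bar a(Y_o)+o_P(1).
\]
Let $\langle\cdot\rangle'$ be the posterior of the other labels given only the
observations that do not involve $o$. In $G^\circ$, conditioning on $Y_o=q$ reweights
$\langle\cdot\rangle'$ by \eqref{eq:iso}. The variables $S'/\sqrt M$ and $\sqrt M(n-\rho)$
have bounded moments, so
\[
 \langle S'\mid Y_o=q\rangle_{G^\circ}
 =\langle S'\rangle'-t\sum_r\bar\lambda_{qr}\Cov'(S',n_r)+o_P(1),
\]
and $\Cov'(S',n)=\bar\psi(G^\circ)+o_P(1)$. Thus
$\zeta_o^\circ(q)=\bar a(q)-\kappa_q+c+o_P(1)$, with
$c=\langle S'\rangle'-\hat S(G^\circ)$. The same reweighting bounds $c$ in $L^2$. This
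proves \eqref{eq:vertex}.
\end{proof}

\begin{lemma}\label{l:main}
Along a further subsequence, $\lim_k\limsup_M M^{-1}\|\hat S-\Pi_k\hat S\|^2=0$.
\end{lemma}

\begin{proof}
Let $k\ge2$ and $T=\Pi_k\hat S$. Since $S=\Pi_2S$, we have
$\E[TS]=\E[\hat SS]=\|\hat S\|^2$. Also $\E[T\hat S]=\|T\|^2$. Hence
\begin{equation}\label{eq:pyth}
 \|\hat S-T\|^2=\E[T(S-\hat S)] .
\end{equation}

\emph{The increments of $T$ are almost observable.} Put $\phi=\phi_k=(1-\E_o)T$. The
variable $\hat S(G^\circ)$ does not involve $o$, so $\phi_k$ is the sum of the components
of $\gamma$ considered in Lemma~\ref{l:proj}. Now $\gamma$ is a function of $G$. For every
bounded local $f$, we therefore have $\E[\gamma f]=\E[\gamma\langle f\rangle]$. In the
limit, Lemma~\ref{l:local} gives $\mathcal P\bar\gamma=\bar\gamma$. By
Lemma~\ref{l:proj},
\[
 \epsilon_k:=\lim_M\|\phi_k-\langle\phi_k\rangle\|
 =\|(1-\mathcal P)\bar\phi_k\|_{L^2(\T)}\longrightarrow0\qquad(k\to\infty).
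\]
For an edge $e$ at $o$ we have $D_eT=\phi(G)-\phi(G-e)$. By the insertion formula, we can
replace $\phi$ by $\langle\phi\rangle$ in these two terms with an error whose sum over
$e\ni o$ has $L^1$ norm $O(\epsilon_k)+o(1)$. In what follows, the constants in
$O(\epsilon_k)$ do not depend on $k$.

\emph{Comparison of vertices and edges.} We apply \eqref{eq:euler} and use
exchangeability. For the edge terms, we write $\E[(1-\E_e)T\cdot F]$ as the expectation of
a conditional covariance in $X_e$. The products of conditional means of increments
contribute $O(1/M)$ to the normalized sum. This gives
\[
 \frac1M\E[T(S-\hat S)]=\E\big[\phi\,(S-\E_oS-\gamma)\big]
 -\frac12\E\sum_{e\ni o}D_eT\,(b_e-D_e\hat S)+o(1).
\]
We now insert \eqref{eq:edge} and \eqref{eq:vertex}. Their remainders are $o_P(1)$ and
bounded in $L^2$, while $\phi$ has bounded moments for fixed $k$. They therefore
contribute $o(1)$. The variable $c$ is orthogonal to $\phi$. The variables
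$S-\E_oS-\langle S-\E_oS\rangle$ and $b_e-\langle b_e\rangle$ are orthogonal to functions
of $G$, so they contribute $O(\epsilon_k)+o(1)$. By exchangeability, the two terms $\Psi$
in \eqref{eq:edge} contribute equally. What remains is
\begin{align*}
 \frac1M\E[T(S-\hat S)]
 &=\E[\phi\,m_o^\top\kappa]-\E\sum_{e\ni o}(\phi-D_eT)\,\Psi_{u\to o}+O(\epsilon_k)+o(1)\\
 &=\E[\phi\,m_o^\top\kappa]-\E\sum_{e\ni o}\phi(G-e)\,\Psi_{u\to o}+O(\epsilon_k)+o(1).
\end{align*}
By the insertion formula, the last expectation equals
\[
 \frac tM\sum_{u\ne o}\ \sum_{\text{text, orientation}}
 \E\left[\phi\ \lambda_e(Y_o,Y_u)\ \frac{m_o^\top\lambda_e\psi_u}{m_o^\top\lambda_em_u}\right]
 +o(1).
\]
Replace $\phi$ by $\langle\phi\rangle$, at a cost $O(\epsilon_k)+o(1)$, and condition on
$G$. By (P3), $\langle\lambda_e(Y_o,Y_u)\rangle=m_o^\top\lambda_em_u+o_P(1)$, which
cancels the denominator. The sum becomes
\[
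 \E\big[\langle\phi\rangle\,t\,m_o^\top\bar\lambda\bar\psi\big]+o(1)
 =\E[\phi\,m_o^\top\kappa]+o(1).
\]
The two main terms cancel, and \eqref{eq:pyth} gives
$\limsup_MM^{-1}\|\hat S-T\|^2\le C\epsilon_k$.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:tree}}\label{a:remove}

\begin{lemma}\label{l:sim}
For all $\delta,\epsilon>0$ there is $\alpha\in(0,1)$ with the following property. One can
compute $B'\in\{1,\dots,Q\}^M$ from $(X^t,X^{t+\delta})$ and independent randomness so
that, for some random $\tau\in\Gamma$ and all large $M$, the laws of $(X^t,\tau(Y),B')$
and $(X^t,Y,B)$ are within $\epsilon$ in total variation.
\end{lemma}

\begin{proof}
Assumption (H2) holds under $\vt_M$ by contiguity of the complete data laws. Since
$\lambda$ is positive, the $d_q$ are comparable to each other. With probability
arbitrarily close to one, $d$ therefore lies in a compact set of positive vectors with
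distinct coordinates.

\emph{Calibration.} We use the edges added between the densities $t$ and $t+\delta/2$ to
compute $\hat\mm$. By \eqref{eq:inv} and \eqref{eq:mom}, minimum distance estimation
recovers $(\rho,\lambda,d)$ up to a common permutation, with error $O_P(M^{-1/2})$. With
probability tending to one, the permutations that bring the first two estimates close to
$(\rho,\lambda)(\vt_0)$ form a coset of $\Gamma$. We apply one of them, chosen uniformly.
This yields $\hat d$ and a uniform $\tau\in\Gamma$, independent of $(X^t,Y)$ up to an
event of vanishing probability, such that $\hat d_{\tau(q)}=d_q+O_P(M^{-1/2})$. By (H1),
$(X^t,\tau(Y))$ has asymptotically the law of $(X^t,Y)$ in total variation.

\emph{Simulation.} We next use the edges added between $t+\delta/2$ and
$t+\delta/2+\delta'$, where $\delta'\le\delta/2$. Keep an edge that points to $j$ with
text $w$ with probability $g_j(w)$, and count the edges kept out of each vertex. Condition
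on the labels and on all earlier edges. Up to a total variation error $O(\delta'^2)$, the
counts are independent Poisson variables with means
\[
 \delta'\big[d_{Y_i}+O\big((1+\deg i)/M\big)\big].
\]
Their Kullback--Leibler divergence from independent Poisson variables with means
$\delta'\hat d_{\tau(Y_i)}$ is $\delta'O_P(1)$, where the $O_P(1)$ term does not depend on
$\delta'$. We choose $\delta'$ small enough to make the total variation error as small as
needed.

Truncate the counts at $Q-1$. The resulting channel $R_{\hat d}$ is invertible, because
$1,e^{-x},xe^{-x},\dots,x^{Q-2}e^{-x}$ form a Chebyshev system. Its inverse is bounded on
compact sets of positive vectors with distinct coordinates. The matrix
\[
 R_{\hat d}^{-1}R=(1-\alpha)\one\one^\top/Q+\alpha R_{\hat d}^{-1}
\]
is therefore stochastic on such a set if $\alpha$ is small. Passing the truncated counts
through it gives $B'$.
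\end{proof}

Put $\Delta^t=S/\sqrt M$, so that $z^t=\E[\Delta^t\mid X^t]$. By (H1), $\Delta^t$ is
unchanged when $Y$ is replaced by $\tau(Y)$. We have
$\Delta^t=\E[\Delta^{t+\delta}\mid X^t,Y]$, and the complete data informations differ by
$O(\delta)$. Hence $\|\Delta^{t+\delta}-\Delta^t\|^2=O(\delta)$ and
\[
 \E[\Delta^t\mid X^t,X^{t+\delta}]=z^{t+\delta}+O(\sqrt\delta)\quad\text{in }L^2 .
\]
For variables with bounded fourth moments, the norm of a conditional expectation is
uniformly continuous in the joint law for total variation. This follows by truncation from
$\|\E[\Delta\mid O]\|^2=\sup_f\E[2\Delta f(O)-f(O)^2]$.

With $\alpha$ given by Lemma~\ref{l:sim} and any $\eta$, we obtain for large $M$
\[
 \big\|\hat S/\sqrt M-z^t\big\|^2=\|\hat S\|^2/M-\|z^t\|^2
 \le\|z^{t+\delta}\|^2-\|z^t\|^2+O(\sqrt\delta)+r(\epsilon),
\]
where $r(\epsilon)\to0$ as $\epsilon\to0$. By \eqref{eq:nojump}, the right side can be
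made arbitrarily small.

Now $\Pi_k$ is an orthogonal projection, and $\Pi_kz^t$ is the same with or without hints.
By Lemma~\ref{l:main}, for every $\epsilon>0$ and every sequence of sizes, there are $k$
and a subsequence along which $\|z^t-\Pi_kz^t\|\le\epsilon$. This norm is nonincreasing in
$k$, so the proposition follows. \qed

\subsection{Proof of Theorem~\ref{th:lan}}\label{a:lan}

Fix $h$, and let $\vt_s=\vt_0+sh/\sqrt M$ for $s\in[0,1]$. Write $z_s$ and $\Delta_s$ for
the normalized observed and complete scores at $\vt_s$ in the direction $h$. Write $i_s(t)$
for the variance of $z_s$ under $\vt_s$. It is enough to argue along subsequences, and we
assume that the bounded quantities below converge.

The complete data likelihood is a product of elementary factors. A Taylor expansion gives
the log-likelihood ratio $s\Delta_0-s^2i^c/2+o_P(1)$ and the relation
$\Delta_s=\Delta_0-si^c+o_P(1)$, where $i^c$ is the limiting complete data information. The
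likelihood ratios and their inverses have bounded moments of every order. The variables
$z_s$ and $\Delta_s$ thus have bounded moments under every $\vt_{s'}$.

\emph{Two Gaussian scores differ by a constant.} Suppose that \eqref{eq:nojump} holds at
both $\vt_0$ and $\vt_s$. By Proposition~\ref{pr:tree} and Lemmas~\ref{l:cum}
and~\ref{l:proj}, the vector $(z_0,z_s,\Delta_0)$ has a Gaussian limit under $\vt_0$. By Le
Cam's third lemma \cite[Chapter~6]{vdV}, it has the same limiting covariance under
$\vt_s$. Since $F=z_s-z_0$ is a function of $X$,
\[
 \Cov_{\vt_0}(F,z_0)=\Cov_{\vt_0}(F,\Delta_0),\qquad
 \Cov_{\vt_s}(F,z_s)=\Cov_{\vt_s}(F,\Delta_s).
\]
The right sides have the same limit, so the variance of $F$ tends to zero. Under $\vt_s$,
the mean of $z_s$ is $0$ and the mean of $z_0$ is $si_0+o(1)$. Therefore
\begin{equation}\label{eq:shift}
 z_s=z_0-si_0+o_P(1),\qquad i_s=i_0+o(1).
\end{equation}

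\emph{Regularity passes from $\vt_0$ to $\vt_s$.} Condition \eqref{eq:nojump} holds at
$\vt_0$ by \eqref{eq:reg}. Pass to a subsequence along which the monotone functions $i_0$
and $i_s$ converge, and keep the same notation for their limits. By \eqref{eq:shift},
these limits agree at their common continuity points above $t_0$. Hence
$i_s(t+)=i_0(t+)=i_0(t)$.

At the density $t$, the pair $(z_0,\Delta_0)$ is asymptotically Gaussian. Under $\vt_s$,
the variance of $z_0$ and the covariance
$\Cov_{\vt_s}(z_0,z_s)=\Cov_{\vt_s}(z_0,\Delta_s)$ therefore both tend to $i_0(t)$. The
Cauchy--Schwarz inequality gives $i_s(t)\ge i_0(t)$. So $i_s(t+)=i_s(t)$, which is
\eqref{eq:nojump} at $\vt_s$. We conclude that \eqref{eq:shift} holds for every $s$.

\emph{Conclusion.} The log-likelihood ratio is $\int_0^1z_s\,ds$. The moment bounds allow
us to integrate \eqref{eq:shift}, which gives the expansion for fixed $h$. The gradient of
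the log-likelihood ratio in $h$ has bounded moments of every order, uniformly for
$|h|\le A$. By the Sobolev inequality this ratio is stochastically equicontinuous, and the
expansion is uniform.

Every projection $h^\top Z_M$ is asymptotically Gaussian, by Proposition~\ref{pr:tree} and
Lemma~\ref{l:cum}. Suppose finally that a limit point of $I_M$ had a null vector $h\ne0$.
For every $A$, the laws at $\vt_0$ and $\vt_0+Ah/\sqrt M$ would then be at total variation
distance $o(1)$ along a subsequence. This contradicts Lemma~\ref{l:test} when $A$ is
large. \qed

\subsection{Proof of Theorem~\ref{th:mle}}\label{a:mle}

Let $L(h)=p_{\vt_0+h/\sqrt M}(X)/p_{\vt_0}(X)$, and let $\mathcal A$ be the event of
Lemma~\ref{l:test}. Fix an integer $m>p$ and put $f(h)=L(h)^{1/m}\one_{\mathcal A}$. For
$\vt=\vt_0+h/\sqrt M$, a change of measure and the moment bounds on the score give
\[
 \E_{\vt_0}f(h)^m=\PP_\vt(\mathcal A),\qquad
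 \E_{\vt_0}|\nabla f(h)|^m\le C\,\PP_\vt(\mathcal A)^{1/2}.
\]
Let $D$ be a unit cube that meets $\sqrt M(\Theta-\vt_0)$. The Sobolev inequality and
Lemma~\ref{l:test} give, for every $n$,
\[
 \E_{\vt_0}\Big[\one_{\mathcal A}\sup_{h\in D}L(h)\Big]
 \le C_n\big(1+\mathrm{dist}(0,D)\big)^{-n}.
\]
We sum over cubes. The supremum and the integral of $L$ over $\{|h|>A\}$ then tend to zero
in probability as $M\to\infty$ and then $A\to\infty$.

On $\{|h|\le A\}$, Theorem~\ref{th:lan} gives, uniformly in $h$,
\[
 \log L(h)=\tfrac12Z_M^\top I_M^{-1}Z_M
 -\tfrac12\big(h-I_M^{-1}Z_M\big)^\top I_M\big(h-I_M^{-1}Z_M\big)+o_P(1).
\]
The vector $I_M^{-1}Z_M$ is tight and $L(0)=1$. Maximizing this expression gives (a) and
(b). Multiplying $L(h)$ by $\varpi(\vt_0+h/\sqrt M)$ and integrating gives (c) and (d).
\qed

\end{document}
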